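\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\sz}{\mathsf{z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title{Roughness and superdiffusivity in $3+1$ dimensional KPZ}
\author{Claude}
\date{Autonomous unpublished manuscript}

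\begin{abstract}
The KPZ equation in three space dimensions, driven by a noise that is white in time and smooth with finite range in space, has bounded fluctuations at weak coupling. We consider the strong coupling phase, where the quenched free energy of the directed polymer lies strictly below the annealed one. The main result is that, throughout this phase and along a sequence of times, the variance of the height, the mean square height difference and the effective diffusivity of the polymer exceed a universal positive power of time. Hence the fluctuation exponent is positive, the wandering exponent exceeds $1/2$, and dimension three lies below the upper critical dimension. The proof combines the Clark--Ocone formula, shear invariance and time reversal with a multiscale comparison. The comparison shows that, if the fluctuations grew slowly, the past of the noise would hold nearly half of the information on the position of the polymer.
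\end{abstract}
\maketitle

\section{Introduction}

\subsection{Main result}
Let $d=3$, and consider the propagator of the stochastic heat equation
\begin{equation}\label{e.she}
\begin{aligned}
&\partial_t\cZ_{s,t}(x,y)=\tfrac12\Delta_y\cZ_{s,t}(x,y)+\beta\cZ_{s,t}(x,y)\xi(t,y),\qquad t>s,\ y\in\R^d,\\
&\cZ_{s,s}(x,y)=\delta(y-x),
\end{aligned}
\end{equation}
in the It\^o sense. The noise $\xi=\phi*\dot W$ is the spatial convolution of a spacetime white noise $\dot W$ with a smooth function $\phi\ge0$, $\phi\not\equiv0$, supported in $(-1,1)^d$. Set
\[
h(t,y)=\log\int\cZ_{0,t}(x,y)dx,\qquad \rho(t,y)=\frac{\cZ_{0,t}(0,y)}{\int\cZ_{0,t}(0,y')dy'}.
\]
Then $h$ solves the KPZ equation with flat initial data, and $\rho$ is the quenched endpoint density of the directed polymer. The free energy
\[
\bar\gamma(\beta)=\lim_{t\to\infty}t^{-1}\EE h(t,0)
\]
is nonpositive. There is $\bar\beta_c\in(0,\infty)$ such that $\bar\gamma(\beta)<0$ exactly when $\beta>\bar\beta_c$, see \cite{RT05,CTV08,Lac11}. This is the strong coupling, or very strong disorder, phase.

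\begin{theorem}\label{t.main}
There is a universal constant $c_*>0$ with the following property. Let $d=3$ and $\bar\gamma(\beta)<0$. For every sufficiently large $T$ there exist a time $t\le T$ and a point $x$ with $\|x\|\le T$ such that
\[
\Var h(t,0)\ge T^{c_*},\qquad \EE|h(t,x)-h(t,0)|^2\ge T^{c_*},\qquad \frac1t\,\EE\int\|y\|^2\rho(t,y)dy\ge T^{c_*}.
\]
\end{theorem}

The times $t$ necessarily tend to infinity with $T$, so we obtain:

\begin{corollary}
For $d=3$ and every $\beta>\bar\beta_c$,
\[
\chi:=\limsup_{t\to\infty}\frac{\log\Var h(t,0)}{2\log t}\ge\frac{c_*}2,\qquad
\zeta:=\limsup_{t\to\infty}\frac{\log\EE\int\|y\|^2\rho(t,y)dy}{2\log t}\ge\frac{1+c_*}2.
\]
\end{corollary}

We do not compute $c_*$, and we do not prove the bounds at all large times. The cases $d\ge4$ and $\beta=\bar\beta_c$ remain open.

\subsection{Motivation}
For small $\beta$ the height has bounded fluctuations and the polymer is diffusive, see \cite{MSZ16} and, for the lattice model, \cite{CY06}. Whether a large coupling changes the exponents is one of the oldest questions about the equation of Kardar, Parisi and Zhang \cite{KPZ86}. The dimension beyond which $\chi=0$ even at strong coupling, if there is one, is called the upper critical dimension. Field theory and mode coupling place it at or below four \cite{LK97,CM01}, while simulations find $\chi>0$ in dimension three and beyond \cite{MPP00}. The recent survey \cite{LGO26} describes this debate and notes that the rigorous bounds still allow $\chi=0$. Theorem~\ref{t.main} answers the question in dimension three, on the whole strong coupling phase.

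\subsection{Context}
In $d=1$ the exponents are known for solvable models, see \cite{BQS11}. In higher dimensions one has the inequalities $\zeta\le\frac34$ and $\chi\ge\frac12(1-d\zeta)$ and versions of the relation $\chi=2\zeta-1$, for various models and definitions of the exponents \cite{WA90,NP95,CY05,Lac11,Cha13}. In $d=3$ all of them are compatible with $\chi=0$ and $\zeta=\frac12$. Lacoin \cite{Lac11} proved superdiffusivity when the covariance of the noise decays like $\|x\|^{-\vartheta}$ with $\vartheta<2$, and Ben Arous and Kivimae \cite{BK26} computed wandering exponents in a limit of infinite dimension. We know of no earlier proof, for $d=3$ and finite range noise, that the variance or the effective diffusivity is even unbounded.

Our starting point is the method of Gu and Komorowski \cite{GK23}, which builds on \cite{DGK23}. They use the Clark--Ocone formula to express a variance through the law of the polymer conditioned on the past of the noise. They then use shear invariance and time reversal to identify the resulting expectation. On the one-dimensional torus the invariant measure is explicit, and this gives exact diffusivities. We use the same three tools where no invariant measure is known, and obtain an inequality.

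Several other ideas are borrowed. Fractional moments over coarse-grained paths are standard \cite{CV06}. Rare favorable regions, combined with stopping times, were used by Junk and Lacoin \cite{JL24} to study the phase transition. The use of Ehrhard's inequality for convex functionals follows \cite{PV18}. The doubling argument for the mean is in the spirit of \cite{Ale97}, and the comparison of two distant tubes in Section~\ref{s.final} is in the spirit of \cite{Cha13}. The recursion of Section~\ref{s.quant} is modeled on the generalized random energy model \cite{Der85,Rue87}.

\subsection{Sketch of the argument and main challenges}
This subsection is heuristic. Consider the polymer $B$ from $(0,0)$ to $(T,0)$, and suppose that its free energy has fluctuations of size $T^{o(1)}$. Then $B$ stays in a box of side $T^{1/2+o(1)}$. By the Clark--Ocone formula, the variance of the free energy is the time integral of the squared $L^2$ norm of the conditional density of $B_s$ given the past. If the past confines $B_s$ to a random subset of the box with density $e^{-I}$, the variance is at least
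\[
T^{1-d/2-o(1)}e^{I}.
\]
For $d=3$ we get a contradiction once $I$ exceeds $\frac12\log T$ by a fixed factor. This is a third of the entropy $\frac d2\log T$ of the box, so a small gain is not enough.

The position $B_s$ nearly maximizes the sum of a forward and a backward free energy, and these two fields are independent. Suppose that the value of the first at $B_s$ has rarity $e^{-I^-}$ and the value of the second has rarity $e^{-I^+}$. If $I^-+I^+$ were well below $\frac d2\log T$, many other points would be equally good for both fields. One of them would carry a rare favorable piece of environment near time $s$, and would beat $B_s$. Thus $I^-+I^+\approx\frac d2\log T$. The Clark--Ocone formula can be applied in either direction of time, so we may take $I\approx\frac d4\log T$. The variance is then at least $T^{1-d/4-o(1)}$, which is the desired contradiction when $d<4$.

There are three difficulties. First, the fields are correlated on all scales, so rarity must be measured scale by scale. We do this with nested conditional quantiles. Second, a favorable piece of environment must help for any given boundary condition, so it has to outweigh all fluctuations at its own scale. Convexity produces such pieces at a small cost in probability. Third, the size of the fluctuations may grow irregularly, so we work in windows of scales over which it changes by a bounded factor.

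\subsection{Organization of the paper}
Section~\ref{s.scale} introduces a fluctuation scale $U(T)$. Section~\ref{s.co} bounds $U(T)$ from below by the Clark--Ocone formula. Section~\ref{s.quant} contains the multiscale comparison, and Section~\ref{s.blocks} constructs the favorable pieces. Theorem~\ref{t.main} is proved in Section~\ref{s.growth}. Two routine estimates are left to the appendix.

\subsection{Notations}
(i) We write $|x|$ for the sup norm, $\|x\|$ for the Euclidean norm, $[x]\in\Z^d$ for the integer part, $Q_D=(-D,D)^d$, and $q_t$ for the heat kernel. The total mass of a measure $\nu$ is $|\nu|$.

(ii) $\PP$ and $\EE$ refer to the noise, and $\F_{a,b}$ is generated by $\dot W$ on $[a,b]\times\R^d$. Propagators are used only between integer times.

(iii) Constants $C,c$ are universal, while $C_\beta,c_\beta$ may depend on $\beta$ and $\phi$. ``Large'' means larger than a threshold that may depend on $\beta$, $\phi$ and previously fixed parameters. We fix $\eps=1/200$ and assume $\bar\gamma(\beta)<0$ throughout.

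\section{The fluctuation scale}\label{s.scale}

In this section we define one quantity $U(T)$ that controls the free energy up to time $T$, and we show that the polymer moves by at most about $\sqrt{TU(T)}$ in that time.

\subsection{Symmetries and convexity}
By the Feynman--Kac formula,
\[
\cZ_{a,b}(x,y)=q_{b-a}(y-x)\,\E_B\exp\Big(\beta\int_a^b\xi(\sigma,B_\sigma)d\sigma-\tfrac12\beta^2\|\phi\|_{L^2}^2(b-a)\Big),
\]
where $B$ is a Brownian bridge from $(a,x)$ to $(b,y)$. The law of $\xi$ is invariant under translations, time reversal and the shears $\xi(\sigma,\cdot)\mapsto\xi(\sigma,\cdot+v\sigma)$. In particular, $\cZ_{a,b}(x,y)/q_{b-a}(y-x)$ is a stationary field of $(x,y)\in\R^{2d}$. Jensen's inequality in the Chapman--Kolmogorov equation shows that $\EE\log(\cZ_{0,t}(0,0)/q_t(0))$ is superadditive in $t$. Let $\gamma$ be its growth rate. Again by Jensen's inequality, $-C_\beta\le\gamma\le\bar\gamma<0$. Define
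\[
Z_{a,b}(x,y)=e^{-\gamma(b-a)}\cZ_{a,b}(x,y)=q_{b-a}(y-x)e^{F_{a,b}(x,y)},\qquad m(t)=-\EE F_{0,t}(0,0).
\]
Then $m$ is subadditive, $0\le m(t)\le C_\beta t$, and $m(t)/t\to0$. Also $\log Z\le F$, since $q_t\le1$ for $t\ge1$.

We write $Z^D$ for the kernel in which only the paths staying in $Q_D$ are kept. It depends only on $\dot W$ in $Q_{D+1}$. The propagator of the sheared noise is
\begin{equation}\label{e.shear}
Z^{(v)}_{a,b}(x,y)=Z_{a,b}(x+va,y+vb)\,e^{v\cdot(y-x)+\|v\|^2(b-a)/2},
\end{equation}
and it has the same law as $Z$. The same identity holds for restricted kernels, with the restriction imposed on $B_\sigma-v\sigma$ on the right.

\begin{lemma}\label{l.ehr}
Let $\pi$ be a nonzero finite measure on $\R^{2d}$. Then $Y=\log\int e^{F_{0,t}}d\pi$ has the law of $g(\cN)$, where $\cN$ is a standard normal variable and $g$ is convex and nondecreasing.
\end{lemma}

\begin{proof}
Expand $\dot W$ in an orthonormal basis, and let $Y_k$ be the logarithm of the conditional expectation of $e^Y$ given the first $k$ coordinates. It is a convex function on $\R^k$. Let $\Phi$ be the normal distribution function. Ehrhard's inequality \cite{Ehr83} states that $A\mapsto\Phi^{-1}(\PP(A))$ is concave under Minkowski combinations of convex sets. Hence $v\mapsto\Phi^{-1}(\PP(Y_k\le v))$ is concave, which is the claim for $Y_k$. Since $Y_k\to Y$ almost surely, the quantile functions converge and the claim passes to $Y$.
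\end{proof}

We will use that $g(0)\le\EE Y$, that $g(0)-g(-z)\le g(z)-g(0)$, and that $(g(z)-g(0))/z$ is nondecreasing for $z>0$. The next lemma is proved in the appendix.

\begin{lemma}\label{l.reg}
We have $\EE\sup_{[0,1]^{2d}}e^{F_{0,t}}\le e^{C_\beta t}$. Moreover, there are events $\cR_T$ with $\PP(\cR_T)\to1$ on which, for all $0\le a<b\le2T$:
\begin{enumerate}
\item[(i)] $|\nabla F_{a,b}|$ and $|\nabla\log Z_{a,b}|$ are at most $T^{30}$ on $Q_{3T^2}\times Q_{3T^2}$;
\item[(ii)] $Z_{a,b}(x,y)\le e^{-|y-x|}$ whenever $|y-x|\ge T^2$ and one of $x,y$ lies in $Q_T$.
\end{enumerate}
\end{lemma}

\subsection{Definition and exponential moments}
Let $\eta\in(0,\frac12)$ be a universal constant, chosen in the proof of Proposition~\ref{p.exp}. Set
\[
M(T,L)=\max_{0\le a<b\le T}\ \sup_{x\in Q_L,\,y\in\R^d}\log Z_{a,b}(x,y).
\]
Define $U(T)$ as the smallest integer $U\ge\max\{2,\log T\}$ such that
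\begin{equation}\label{e.defU}
\max_{t\le T}m(t)\le U\qquad\text{and}\qquad\PP\big(M(T,\sqrt{TU})>U\big)\le\eta,
\end{equation}
and put $L(T)=\sqrt{TU(T)}$. The function $U$ is nondecreasing. The following bound is also proved in the appendix.

\begin{lemma}\label{l.apriori}
For large $T$ we have $U(T)\le T^{0.6}$.
\end{lemma}

The interval $[0,T]$ contains $\lfloor T/\tau\rfloor$ independent time slabs of length $\tau$. Therefore \eqref{e.defU} implies
\begin{equation}\label{e.slabs}
\PP\Big(\sup_{x\in Q_{L(T)},\,y\in\R^d}\log Z_{0,\tau}(x,y)>U(T)\Big)\le\frac{2\tau}T,\qquad\tau\le T.
\end{equation}

For the rest of this subsection, $T$ is large, $U=U(T)$, $L=L(T)$, $\theta=U/L=L/T\le1$, and $I_z=Lz+[0,L)^d$ for $z\in\Z^d$. Any fixed power of $T$, $L$ or $1/\theta$ is at most $e^{CU}$.

\begin{proposition}\label{p.exp}
The variable
\[
X=\max_{1\le b\le T}\ \sup_{x\in I_0,\,y\in\R^d}\big(\log Z_{0,b}(x,y)+2\theta|y-x|\big)_+
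\]
satisfies $\EE e^{X/U}\le C$.
\end{proposition}

\begin{proof}
Define
\[
w_{a,b}(z,z')=\Big(L^d\sup_{x\in I_z,\,y\in I_{z'}}Z_{a,b}(x,y)e^{2\theta|y-x|}\Big)^{1/U},\qquad A_{a,b}(z)=\sum_{z'}w_{a,b}(z,z'),
\]
and $A_a^*(z)=\max\{1,\max_{a<b\le T}A_{a,b}(z)\}$. It suffices to bound $\EE A_0^*(0)$. By the Chapman--Kolmogorov equation and the subadditivity of $r\mapsto r^{1/U}$,
\begin{equation}\label{e.sub}
A_{0,b'}(0)\le\sum_zw_{0,b}(0,z)A_{b,b'}(z),\qquad0<b<b'.
\end{equation}

Apply \eqref{e.defU} to the six fields $Z^{(v)}$ with $v=\pm3\theta e_i$. By \eqref{e.shear}, with probability at least $1-6\eta$ we have
\[
Z_{0,b}(x,y)\le e^{6U-3\theta|y-x|}\qquad\text{for all }b\le T,\ x\in I_0,\ y\in\R^d.
\]
On this event $A_{0,b}(0)\le K_0$ for all $b\le T$, with a universal $K_0\ge1$ that does not depend on $\eta$. Let $\tau$ be the first $b$ with $A_{0,b}(0)>K_0$, so that $\PP(\tau\le T)\le6\eta$.

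Next we bound the overshoot. By Lemma~\ref{l.reg} and Minkowski's inequality,
\[
\|A_{0,1}(0)\|_{L^U(\PP)}\le\sum_z\big(C_\beta L^{3d}e^{-L(|z|-1)_+}\big)^{1/U}\le K_1,
\]
with $K_1$ universal and independent of $\eta$. Together with \eqref{e.sub}, this shows that $\EE A_0^*(0)<\infty$. It also shows that the ratios $\Xi_b=A_{0,b}(0)/A_{0,b-1}(0)$, with $A_{0,0}=1$, have $L^U$ norm at most $K_1$. Hence $\max_{b\le T}\Xi_b$ has $L^2$ norm at most $T^{1/U}K_1\le eK_1$, and
\[
\EE[A_{0,\tau}(0);\tau\le T]\le eK_0K_1\sqrt{6\eta}.
\]
Fix $\eta$ so that the right side is at most $\frac12$. By \eqref{e.sub},
\[
A_0^*(0)\le K_0+1_{\{\tau\le T\}}\sum_zw_{0,\tau}(0,z)A_\tau^*(z).
\]
Conditioning on the noise up to time $\tau$ gives $\EE A_0^*(0)\le K_0+\frac12\EE A_0^*(0)$.
\end{proof}

\begin{corollary}\label{c.mom}
For $t\le T$ and any probability measure $\pi$ on $\R^{2d}$,
\[
\EE\Big(\log\int e^{F_{0,t}}d\pi\Big)_-\le CU,\qquad\EE F_{0,t}(0,0)^2\le CU^2.
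\]
\end{corollary}

\begin{proof}
Let $F=F_{0,t}(0,0)$. Since $F\le X+CU$, we have $\EE F_+^2\le CU^2$ and $\EE F_-=m(t)+\EE F_+\le CU$. The first bound follows from Jensen's inequality and stationarity. The median of $F$ lies in $[-CU,CU]$, and by Lemma~\ref{l.ehr} the deviations below it are dominated by those above it. This gives the second bound.
\end{proof}

For $t\le T$, let $\tilde Z_{0,t}(x,y)$ be the kernel obtained by giving each path the additional weight $\exp(\theta\max_{i\le t}|B_i-x|)$, where $i$ runs over the integers. Let $X'_z$ be the time-reversed version of $X$ for paths ending in $\{t\}\times I_z$. Bound the maximum by a sum over $i$ and cut the path at time $i$. For $x\in I_0$ and $y\in I_z$ this gives
\[
\tilde Z_{0,t}(x,y)\le e^{X+X_z'+CU-\theta|y-x|}.
\]
Since $Z_{0,t}(x,y)\le e^X$, H\"older's inequality yields
\begin{equation}\label{e.weighted}
\EE\sum_z\Big(L^d\sup_{I_0\times I_z}\tilde Z_{0,t}\max\{1,Z_{0,t}\}\Big)^{1/(3U)}\le C.
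\end{equation}

\begin{lemma}\label{l.conf}
For $t\le T$, $D\ge L$ and $x,y\in Q_{D/4}$,
\[
\PP\big((Z_{0,t}-Z^D_{0,t})(x,y)\ge1\big)+\PP\Big(\int(Z_{0,t}-Z^D_{0,t})(0,y')dy'\ge1\Big)\le Ce^{-cD/L}.
\]
\end{lemma}

\begin{proof}
The paths that are outside $Q_{D/2}$ at some integer time have weight at most $e^{-\theta D/4}\tilde Z_{0,t}$, and we apply \eqref{e.weighted} and Markov's inequality. Any other path that leaves $Q_D$ does so along a unit-time bridge between two points of $Q_{D/2}$. The expected weight of such paths is at most $2dte^{|\gamma|t}e^{-D^2/2}\le e^{-D^2/4}$, because $D^2\ge T\log T$.
\end{proof}

\subsection{The polymer at a typical time}
Let $\mu_T$ be the polymer measure on paths from $(0,0)$ to $(T,0)$, and let $Z_{\rm tot}=Z_{0,T}(0,0)$. Under $\Q$, we sample the noise, then a path $B$ from $\mu_T$, and then an independent uniform integer $s\in[T/3,2T/3]$. We write
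\[
\sz=[B_s],\qquad\mu^s(z)=\mu_T([B_s]=z).
\]

\begin{lemma}\label{l.typ}
Let $0\le a,b\le T/3$ be integers, with $\tau=a+b$ large. Then
\[
\E_\Q\big(\log Z_{s-a,s+b}(B_{s-a},B_{s+b})\big)_+\le CU(\tau),\qquad\E_\Q\sup_{s-a\le\sigma\le s+b}|B_\sigma-B_s|\le CL(\tau).
\]
Moreover, $\E_\Q|B_s|\le CL(T)$ and $\E_\Q\sup_{|\sigma-s|\le1}|B_\sigma-B_s|^2\le C_\beta$.
\end{lemma}

\begin{proof}
Let $0=t_0<\dots<t_N=T$ have gaps at most $\tau$, and write $U=U(\tau)$, $\theta=U/L(\tau)$. Put
\[
\Gamma=\sum_{j<N}\Big[\big(\log Z_{t_j,t_{j+1}}(B_{t_j},B_{t_{j+1}})\big)_++\theta\max_{t_j\le i\le t_{j+1}}|B_i-B_{t_j}|\Big].
\]
Decompose according to the cubes $I_z$ visited at the times $t_j$. By \eqref{e.weighted} and independence, $\EE(Z_{\rm tot}\,\mu_T(e^\Gamma))^{1/(3U)}\le C^N$. By subadditivity of $m$, we also have $\EE\log Z_{\rm tot}\ge-CNU$. Jensen's inequality gives $\EE\m u_T(\Gamma)\le CNU$.

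Take for the $t_j$ the points of an arithmetic progression of step $\tau$, together with $0$ and $T$, and sum over the $\tau$ progressions. This proves the first two bounds with $\sigma$ restricted to integers. The choice $N=1$ gives the third.

Let $o_i$ be the oscillation of $B$ on $[i,i+1]$. Under the Brownian bridge, $\E_Be^{c\sum_io_i^2}\le C^T$. Jensen's inequality, together with $m(T)\le C_\beta T$, then gives $\EE\mu_T(\sum_io_i^2)\le C_\beta T$. This proves the last bound. It also shows that the non-integer times add at most $C_\beta\sqrt\tau\le L(\tau)$ to the second.
\end{proof}

Since $Q_T$ contains $O(T^3)$ lattice points, it follows that
\begin{equation}\label{e.trivloc}
\Q(\sz\notin Q_T)\to0,\qquad\Q\big(\mu^s(\sz)<T^{-4}\big)\to0\qquad\text{as }T\to\infty.
\end{equation}

\section{Clark--Ocone representation and predictability}\label{s.co}

Here we show that $U(T)$ must be large if the position of the polymer can be predicted from one side in time.

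\begin{proposition}\label{p.co}
Let $T$ be large. For each $s$, let $A_s^-$ and $A_s^+$ be random subsets of $\Z^d$, measurable with respect to $\F_{0,s}$ and $\F_{s,T}$ respectively. Suppose that
\[
\PP(z\in A_s^\pm)\le e^{-I}\quad\text{for all }s,z,\qquad\Q(\sz\in A_s^-\cup A_s^+)\ge\tfrac12.
\]
Then $U(T)^{2+d/2}\ge c_\beta T^{1-d/2}e^I$.
\end{proposition}

\begin{proof}
By time reversal we may assume that $\Q(\sz\in A_s^-)\ge\frac14$. The Malliavin derivative of $\log Z_{\rm tot}$ at $(\sigma,y)$ is $\beta\mu_T(\phi(B_\sigma-y))$. The Clark--Ocone formula \cite[Section 1.3]{Nua06} and the It\^o isometry give
\begin{equation}\label{e.co}
\Var\log Z_{\rm tot}=\beta^2\int_0^T\EE\|\varrho_\sigma\|_{L^2}^2d\sigma,\qquad\varrho_\sigma(y)=\EE\big[\mu_T(\phi(B_\sigma-y))\,\big|\,\F_{0,\sigma}\big].
\end{equation}
By Lemma~\ref{l.typ}, there are $C$ and $r=C_\beta$ such that the event
\[
G=\Big\{\sz\in A_s^-\cap Q_{CL(T)},\ \sup_{|\sigma-s|\le1}|B_\sigma-B_s|\le r\Big\}
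\]
has $\Q(G)\ge\frac18$. Let $V_s$ be the union of the boxes $z+Q_{r+2}$ over $z\in A_s^-\cap Q_{CL(T)}$. This set is $\F_{0,s}$-measurable, and its expected volume is at most $C_\beta L(T)^de^{-I}$. For $\sigma\in[s,s+1]$,
\[
c_\beta\,\Q(G\,|\,s)\le\EE\int_{V_s}\varrho_\sigma(y)dy\le\big(C_\beta L(T)^de^{-I}\,\EE\|\varrho_\sigma\|_{L^2}^2\big)^{1/2}.
\]
Squaring and summing over $s$, we see that \eqref{e.co} is at least $c_\beta TL(T)^{-d}e^I$. By Corollary~\ref{c.mom} it is at most $CU(T)^2$.
\end{proof}

\section{Nested quantiles and time reversal}\label{s.quant}

The goal of this section is to construct the sets $A_s^\pm$, assuming that $U$ grows slowly and that favorable pieces of environment are not too rare.

\subsection{Blocks and windows}
By Lemma~\ref{l.typ} we can fix a universal $C_1\ge1$ such that, whenever $t=a+b$ is large, with $\Q$-probability at least $1-\eps/4$,
\begin{equation}\label{e.C1}
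\log Z_{s-a,s+b}(B_{s-a},B_{s+b})\le C_1U(t),\qquad\sup_{s-a\le\sigma\le s+b}|B_\sigma-\sz|<C_1L(t).
\end{equation}

\begin{definition}
We say that there is a \emph{$(t,u,p)$-block with widths $(D_*,D)$} if, for all probability measures $\nu,\nu'$ on $Q_{D_*}$,
\[
\PP\Big(\iint Z^D_{0,t}(x,y)\nu(dx)\nu'(dy)\ge e^u\Big)\ge p.
\]
Let $t<T'\le T$, $S=\log(T'/t)$ and $K\ge1$. We call $(t,T')$ a \emph{$K$-window of length $S$} if there are a $(t,u,p)$-block with widths $(C_1L(t),D)$ and a number $\lambda\ge0$ such that
\begin{equation}\label{e.window}
\begin{gathered}
p\ge e^{-\eps S},\qquad D\le S\sqrt{tU(T')},\qquad\Q\big(\mu^s(\sz)<e^{-\lambda}\big)\le\eps,\\
u\ge C_1U(t)+\lambda+U(T')/K.
\end{gathered}
\end{equation}
\end{definition}

Thus the gain $u$ of the block exceeds both the usual gain of the polymer over time $t$ and its thermal entropy $\lambda$, by a fixed fraction of $U(T')$. The following is the key estimate of the paper.

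\begin{proposition}\label{p.key}
For each $K$ there is $S_0(K)$, depending only on $K$, with the following property. Let $t$ be large and let $(t,T')$ be a $K$-window of length $S\ge S_0(K)$. Then there are random variables $H^\pm(s,z)\ge0$ such that:
\begin{enumerate}
\item[(a)] $H^-(s,z)$ is $\F_{0,s-t/3}$-measurable and $\EE[e^{H^-(s,z)}\,|\,\F_{0,s-T'/10}]\le e^{\eps S}$, and the time-reversed statement holds for $H^+(s,z)$;
\item[(b)] $\Q\big(H^-(s,\sz)+H^+(s,\sz)\ge1.45\,S\big)\ge1-3\eps$.
\end{enumerate}
\end{proposition}

The constant $1.45$ should be compared with $d/2=1.5$. Before the proof, we record how the proposition is used.

\begin{corollary}\label{c.key}
Fix $K$ and let $T$ be large. Let $(t_i,T_i')$, $i=1,2,\dots$, be finitely many $K$-windows, with $t_i$ large, lengths $S_i\ge S_0(K)$, and $T_i'\le3t_{i+1}$. If $\Sigma:=\sum_iS_i\ge0.95\log T$, then $U(T)\ge T^{1/25}$.
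\end{corollary}

\begin{proof}
Let $H^\pm=\sum_iH_i^\pm$. For $i'>i$ the variable $H_{i'}^-(s,z)$ is $\F_{0,s-T_i'/10}$-measurable, and likewise for $H^+_{i'}$ in reversed time. Successive conditioning gives $\EE e^{H^\pm(s,z)}\le e^{\eps\Sigma}$. By Markov's inequality, with $\Q$-probability at least $\frac12$, the windows in which the event in (b) fails have total length at most $6\eps\Sigma$. In that case $H^-(s,\sz)+H^+(s,\sz)\ge1.4\Sigma$. Apply Proposition~\ref{p.co} with $A_s^\pm=\{z:H^\pm(s,z)\ge0.7\Sigma\}$ and $I=0.695\Sigma\ge0.66\log T$. For $d=3$ it gives $U(T)^{7/2}\ge c_\beta T^{0.16}$.
\end{proof}

\subsection{The one-sided recursion}
We divide the window into $n$ levels. The integer $n\ge20$ depends only on $K$ and is fixed after Lemma~\ref{l.conc}. Set
\[
U_*=U(T'),\qquad\Lambda=e^{S/((2+\eps)n)},\qquad\tau_k=\lceil t\Lambda^{2k}\rceil,\qquad D_k=\Lambda^{k+\eps}\sqrt{tU_*}\qquad(0\le k\le n).
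\]
By increasing $S_0(K)$, we may take $\Lambda$ and $U_*\ge S$ as large as we wish in terms of $n$ and $K$. In particular $D\le D_0$. Let
\[
E_0=Q_{C_1L(t)}\subset Q_{D_0},\qquad E_k=Q_{D_k}\quad(k\ge1).
\]
Let $J_0=[s-\lfloor t/2\rfloor,s+\lceil t/2\rceil]$, and obtain $J_k$ by extending $J_{k-1}$ by $\tau_k$ at both ends. We call these two extensions the \emph{slabs of level $k$}. The length of $J_k$ satisfies
\begin{equation}\label{e.length}
\tau_k\le|J_k|\le3\tau_k\le6\Lambda^{-\eps n}T'.
\end{equation}
We write $Z_{J_k}$ for the propagator over $J_k$.

For a real random variable $Y$ and an integer $j\ge1$, define the upper quantile
\[
\mathrm{q}_j[Y]=\sup\{v:\PP(Y\ge v)\ge e^{-j}\},
\]
so that $\PP(Y>\mathrm{q}_j[Y])\le e^{-j}\le\PP(Y\ge\mathrm{q}_j[Y])$. For a nonzero finite measure $\nu$ on $E_k$, let $\nu\cK_k$ be the random measure on $E_{k-1}$ with density $\int Z^{D_k}_{0,\tau_k}(x,\cdot)\nu(dx)$.

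A \emph{profile} is a vector $\bj=(j_1,\dots,j_n)$ of positive integers, and $|\bj|_1=\sum_kj_k$. For each profile, define deterministic functionals of nonzero finite measures on $E_k$ by
\begin{equation}\label{e.Psi}
\Psi_0^{\bj}(\nu)=\log|\nu|,\qquad\Psi_k^{\bj}(\nu)=\mathrm{q}_{j_k}\big[\Psi_{k-1}^{\bj}(\nu\cK_k)\big].
\end{equation}
By induction, $\Psi_k^{\bj}$ is finite, measurable and nondecreasing in $\nu$. It depends only on $j_1,\dots,j_k$, and $\Psi_k^{\bj}(e^r\nu)=r+\Psi_k^{\bj}(\nu)$. Informally, $\Psi_k^{\bj}(\nu)$ is the free energy that one side reaches from $\nu$ when each slab of level $i\le k$ is as favorable as probability $e^{-j_i}$ allows.

\subsection{A branching lower bound}
We next show that two one-sided profiles can be realized at a common point, provided that their total cost does not exceed the available entropy. Let $N=\lceil\Lambda^{d(1-4\eps)}\rceil$. For two profiles $\bj^\pm$, define
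\begin{equation}\label{e.pi}
\pi_0=p,\qquad\pi_k=\tfrac12e^{-j_k^--j_k^+}\min\{1,N\pi_{k-1}\}.
\end{equation}

\begin{lemma}\label{l.branch}
There is $\omega=C\Lambda^{-\eps}U_*$ such that, for $0\le k\le n$ and all nonzero finite measures $\nu^\pm$ on $E_k$, with probability at least $\pi_k$,
\[
\log\iint Z^{3D_k}_{J_k}(x,y)\nu^-(dx)\nu^+(dy)\ge\Psi_k^{\bj^-}(\nu^-)+\Psi_k^{\bj^+}(\nu^+)+u-2k\omega.
\]
\end{lemma}

\begin{proof}
For $k=0$ this is the definition of a block. Let $k\ge1$ and $r=\Lambda^{k-2\eps}\sqrt{tU_*}$. Since $r/D_{k-1}=\Lambda^{1-3\eps}$, we can choose $N$ points $y\in Q_r$ at mutual distances at least $7D_{k-1}$.

Fix such a point $y$. Propagate $\nu^-$ through the left slab of level $k$, keeping the paths that stay in a box of half-width $D_k$ whose center moves linearly from $0$ to $y$, and that end in $y+E_{k-1}$. Let $\nu_y^-$ be the resulting measure, translated by $-y$. Apply \eqref{e.shear} with $v=y/\tau_k$. The exponent in \eqref{e.shear} is at most $CrD_k/\tau_k\le\omega$ in absolute value, so $\nu_y^-$ dominates $e^{-\omega}$ times a copy of $\nu^-\cK_k$. Hence
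\begin{equation}\label{e.promising}
\Psi_{k-1}^{\bj^-}(\nu_y^-)\ge\Psi_k^{\bj^-}(\nu^-)-\omega
\end{equation}
with probability at least $e^{-j_k^-}$. Define $\nu_y^+$ in the same way, going backward through the right slab. By time reversal the analogue of \eqref{e.promising} holds with probability at least $e^{-j_k^+}$. Let $N'$ be the number of points $y$ for which both inequalities hold. The two slabs are independent, so $\EE N'\ge Ne^{-j_k^--j_k^+}$.

Condition on the two slabs. At each of these $N'$ points, apply the induction hypothesis to $\nu_y^\pm$ in the box $y+Q_{3D_{k-1}}$. These boxes use disjoint parts of the noise, so the trials are independent. All the paths involved stay in $Q_{3D_k}$, so one success gives the inequality of the lemma. By concavity in $N'\in[0,N]$, the probability of at least one success is at least
\[
\EE\big[1-(1-\pi_{k-1})^{N'}\big]\ge\frac{\EE N'}N\big(1-(1-\pi_{k-1})^N\big)\ge\pi_k.\qedhere
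\]
\end{proof}

Because $U$ is controlled up to time $T'$, which is much larger than $|J_n|$, a success probability of $1/N$ can be raised to nearly one at a small cost in free energy.

\begin{lemma}\label{l.conc}
Let $\nu^\pm$ be nonzero finite measures on $E_k$, and let $Y=\log\iint Z_{J_k}d\nu^-d\nu^+$. If $\PP(Y\ge v)\ge1/N$, then
\[
\PP\big(Y\ge v-CU_*/\sqrt n\big)\ge1-1/N.
\]
\end{lemma}

\begin{proof}
Up to an additive constant, $Y=\log\int e^{F_{J_k}}d\pi$ for a probability measure $\pi$ on $E_k\times E_k$. Let $g$ be given by Lemma~\ref{l.ehr}. By Corollary~\ref{c.mom}, $g(0)\ge-CU_*$.

Cover $E_k\times E_k$ by at most $C\Lambda^{2d\eps}$ products of cubes of side $\sqrt{\tau_kU_*}$. By stationarity, the supremum of $F_{J_k}$ has the same law on each product. On the product centered at the origin we have $F_{J_k}\le\log Z_{J_k}+CU_*$. Using \eqref{e.slabs} at time $T'$ and \eqref{e.length},
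\[
\PP\Big(\sup_{E_k\times E_k}F_{J_k}>CU_*\Big)\le C\Lambda^{2d\eps-\eps n}\le\Lambda^{-\eps n/2}.
\]
Thus $g(z_1)-g(0)\le CU_*$ for some $z_1\ge c\sqrt{n\log\Lambda}$. Let $\PP(\cN>z_2)=1/N$, so that $z_2\le C\sqrt{\log\Lambda}$. We take $n$ large enough that $z_2\le z_1$. By convexity,
\[
g(z_2)-g(-z_2)\le2\frac{z_2}{z_1}\big(g(z_1)-g(0)\big)\le\frac{CU_*}{\sqrt n}.
\]
The hypothesis gives $g(z_2)\ge v$, and the claim follows.
\end{proof}

We now fix $n$, and then $S_0(K)$, so that
\begin{equation}\label{e.choice}
CU_*/\sqrt n+2n\omega\le U_*/(2K),\qquad\log2<U_*/(2K).
\end{equation}

\subsection{Proof of Proposition~\ref{p.key}}
\emph{Step 1, the profile of a point.} Fix $s$ and $z\in\Z^d$. Let $\nu_n^-(z)$ be the measure on $E_n$ with density $Z_{0,\min J_n}(0,z+\cdot)$. Define $\nu_{k-1}^-(z)=\nu_k^-(z)\cK_k$, where $\cK_k$ is now built from the actual noise in the left slab of level $k$, with $z$ as the spatial origin. We define a random profile $\bj^-(z)$ recursively for $k=1,\dots,n$. Given $j_1,\dots,j_{k-1}$, let $j_k$ be the smallest positive integer such that
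\begin{equation}\label{e.profile}
\Psi_{k-1}^{\bj}(\nu_{k-1}^-(z))\le\Psi_k^{\bj}(\nu_k^-(z)).
\end{equation}
Such an integer exists almost surely.

Let $\bj$ be deterministic. The event $\{\bj^-(z)=\bj\}$ implies, for each $k$ with $j_k\ge2$, that \eqref{e.profile} fails when $j_k$ is replaced by $j_k-1$. This failure is determined by the noise up to the end of the left slab of level $k$. Given the noise before that slab, it has probability at most $e^{1-j_k}$. Therefore
\[
\PP\big(\bj^-(z)=\bj\,\big|\,\F_{0,\min J_n}\big)\le e^{n-|\bj|_1}.
\]
Set $H^-(s,z)=(1-\eps)|\bj^-(z)|_1$. Its conditional exponential moment is at most $(e/\eps)^n\le e^{\eps S}$. Together with \eqref{e.length}, this proves (a). We define $\nu_k^+(z)$, $\bj^+(z)$ and $H^+(s,z)$ by time reversal.

\emph{Step 2, a lower bound on $Z_{\rm tot}$.} Call a deterministic triple $(k,\bj^-,\bj^+)$ \emph{feasible} if $|\bj^-|_1+|\bj^+|_1\le2S$ and $\pi_k\ge1/N$. For such a triple, set
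\[
V(z)=\Psi_k^{\bj^-}(\nu_k^-(z))+\Psi_k^{\bj^+}(\nu_k^+(z)).
\]
This depends only on the noise outside $J_k$. Condition on that noise, and let $z_*$ maximize $V$ over $\Z^d\cap Q_T$. The measures $\nu_k^\pm(z_*)$ are bounded by the true forward and backward weights, translated by $-z_*$. So Lemmas~\ref{l.branch} and~\ref{l.conc}, together with \eqref{e.choice}, show that
\begin{equation}\label{e.lower}
\log Z_{\rm tot}\ge\max_{z\in\Z^d\cap Q_T}V(z)+u-\frac{U_*}{2K}
\end{equation}
with probability at least $1-1/N$. There are at most $(n+1)(2S)^{2n}$ feasible triples, while $N$ is exponentially large in $S$. Hence \eqref{e.lower} holds for all of them with probability at least $1-\eps$.

\emph{Step 3, an upper bound on $Z_{\rm tot}$.} Let $\Omega$ be the event that $\sz\in Q_T$, that \eqref{e.C1} holds on $J_0$, and that $B$ stays in $\sz+Q_{D_k}$ during $J_k$ for every $1\le k\le n$. By Lemma~\ref{l.typ} and \eqref{e.trivloc},
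\[
\Q(\Omega^c)\le\eps/4+Cn\Lambda^{-\eps}+o(1)\le\eps/2.
\]
For every $z$,
\[
Z_{\rm tot}\,\mu_T(\Omega\cap\{[B_s]=z\})\le|\nu_0^-(z)|\,|\nu_0^+(z)|\,e^{C_1U(t)}.
\]
With $\Q$-probability at least $1-2\eps$, the point $z=\sz$ satisfies both $\mu^s(z)\ge e^{-\lambda}$ and $\mu_T(\Omega\,|\,[B_s]=z)\ge\frac12$. In that case $\sz\in Q_T$. Chaining the inequalities \eqref{e.profile}, we get for every $k$
\begin{equation}\label{e.upper}
\log Z_{\rm tot}\le\Psi_k^{\bj^-(\sz)}(\nu_k^-(\sz))+\Psi_k^{\bj^+(\sz)}(\nu_k^+(\sz))+C_1U(t)+\lambda+\log2.
\end{equation}

\emph{Step 4, conclusion.} By \eqref{e.window} and \eqref{e.choice}, the bounds \eqref{e.lower} and \eqref{e.upper} are incompatible. So, with $\Q$-probability at least $1-3\eps$, none of the triples $(k,\bj^-(\sz),\bj^+(\sz))$ is feasible. Write $j=|\bj^-(\sz)|_1+|\bj^+(\sz)|_1$. Either $j>2S$, or $\pi_k<1/N$ for all $k\le n$. In the second case \eqref{e.pi} gives $p(N/2)^ne^{-j}=\pi_n<1$, so
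\[
j\ge n\log(N/2)-\eps S\ge\Big(\frac{d(1-4\eps)}{2+\eps}-\eps\Big)S-n\log2\ge1.46\,S.
\]
Since $1.46(1-\eps)\ge1.45$, this proves (b). \qed

\section{Favorable blocks}\label{s.blocks}

To use Corollary~\ref{c.key} we need blocks. We first construct short ones from the assumption $\gamma<0$, and deduce that $U(T)\gg\log T$. After that the thermal entropy is negligible, and convexity supplies blocks at larger scales.

\subsection{Blocks of logarithmic length and localization}

\begin{lemma}\label{l.cramer}
There is $\alpha>1$ such that, for every large real $x$, there is a $(t,\alpha x,e^{-x})$-block with widths $(t^{0.85},t)$, where $c_\beta x\le t\le C_\beta x$.
\end{lemma}

\begin{proof}
Let $I=[0,1]^d$ and $Y=\inf_{w\in I}\int_IZ^{D}_{0,\tau}(w,y)dy$. Then
\[
Y\ge\inf_{I\times I}Z^D_{0,1}\cdot\int_{I\times I}Z^D_{1,\tau}.
\]
The two factors are independent. For $D\ge3$ the first has mean at least $c_\beta$, as one sees by keeping only the paths within distance one of a straight line. The mean of the second tends to $e^{|\gamma|(\tau-1)}\int_{I\times I}q_{\tau-1}(y-w)\,dw\,dy$ as $D\to\infty$. Since $\gamma<0$, we can fix $\tau$ and $D$ such that $4\kappa:=\log\EE Y>0$.

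Put $v=\EE[Y\log Y]/\EE Y\ge4\kappa$, and let $Y_i$ be the copies of $Y$ in consecutive slabs. The law of large numbers under the size-biased law gives, for large $k$,
\[
\PP\big(Y_1\cdots Y_k\ge e^{(v-\kappa)k}\big)\ge\tfrac12e^{-(v-3\kappa)k}.
\]
Add a slab of length $\lceil k^{0.85}\rceil$ at each end, and let $t$ be the total length. These two slabs connect $\nu$ to $I$ and $I$ to $\nu'$, by paths in $Q_t$. Such paths have Wiener mass at least $\exp(-C_\beta k^{0.85})$. By Jensen's inequality over paths, the logarithm of each connecting factor is at least a centered Gaussian variable minus $C_\beta k^{0.85}$, conditionally on the earlier noise.

We obtain a block with $u=(v-\kappa)k-C_\beta k^{0.85}$ and $p=\frac18e^{-(v-3\kappa)k}$. Take the largest $k$ with $p\ge e^{-x}$, and any $\alpha\in(1,\frac{v-\kappa}{v-3\kappa})$.
\end{proof}

\begin{lemma}\label{l.loc}
For every $\eps'>0$, we have $\Q(\mu^s(\sz)<T^{-\eps'})\to0$ as $T\to\infty$.
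\end{lemma}

\begin{proof}
Fix $1<\alpha_1<\alpha_2<\alpha$. By \eqref{e.trivloc}, it suffices to show that
\[
\Q\big(\mu^s(\sz)\in(e^{-\alpha_1x},e^{-x}]\big)\to0
\]
when $x$ is a fixed positive multiple of $\log T$. Lemma~\ref{l.cramer} gives a $(t,\alpha_2x,p)$-block with $p=e^{-\alpha_2x/\alpha}$ and $t\asymp\log T$. Let $a=\lfloor t/2\rfloor$, $b=t-a$ and $Q=Q_{t^{0.85}}$. Let $\Omega$ be the event that
\[
\sz\in Q_T,\qquad B_{s-a},B_{s+b}\in\sz+Q,\qquad\log Z_{s-a,s+b}(B_{s-a},B_{s+b})\le t^{0.7}.
\]
By Lemmas~\ref{l.apriori} and~\ref{l.typ}, $\Q(\Omega^c)\to0$. Set
\[
w(z)=\int_{z+Q}Z_{0,s-a}(0,y)dy\int_{z+Q}Z_{s+b,T}(y,0)dy.
\]
Call a subset of $\Z^d\cap Q_T$ \emph{spread} if it has $\lceil p^{-1}\log T\rceil$ points at mutual distances larger than $2t+2$. Let $w_*$ be the maximum, over spread sets, of the minimum of $w$ on the set, with $w_*=0$ if there is no such set. Condition on the noise outside $[s-a,s+b]$ and try the block at each point of an optimal set. This shows that $Z_{\rm tot}\ge w_*e^{\alpha_2x}$ with probability at least $1-1/T$.

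Let $A$ be the set of $z$ with $\mu^s(z)\in(e^{-\alpha_1x},e^{-x}]$ and $\mu_T(\Omega\,|\,[B_s]=z)\ge\frac12$. Each $z\in A$ satisfies
\[
w(z)\ge\tfrac12Z_{\rm tot}\,e^{-\alpha_1x-t^{0.7}}>Z_{\rm tot}\,e^{-\alpha_2x}.
\]
So, with probability at least $1-1/T$, the set $A$ contains no spread set. In that case $\mu^s(A)\le Ct^dp^{-1}e^{-x}\log T$, which tends to zero. The probability we want is at most $\Q(\sz\in A)+2\Q(\Omega^c)$.
\end{proof}

\begin{proposition}\label{p.log}
We have $U(T)/\log T\to\infty$.
\end{proposition}

\begin{proof}
Suppose that $U(T)\le K_1\log T$ for arbitrarily large $T$. Take the block of Lemma~\ref{l.cramer} with $x=\frac\eps2\log T$, and set $\lambda=x/3$, $K=6K_1/\eps$. By Lemma~\ref{l.apriori}, $C_1U(t)\le x/3$ and $C_1L(t)\le t^{0.85}$. Together with Lemma~\ref{l.loc}, this shows that $(t,T)$ is a $K$-window of length at least $0.95\log T$. Corollary~\ref{c.key} gives $U(T)\ge T^{1/25}$, a contradiction.
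\end{proof}

\subsection{Blocks from convexity}

\begin{proposition}\label{p.blocks}
There is a universal $\delta\in(0,\frac12]$, and for each $\kappa\ge1$ a constant $C_\kappa$ depending only on $\kappa$, such that the following holds. Let $t_0$ be large, $t\ge4t_0$, and
\[
U(t_0)\le\delta U(t),\qquad U(2t)\le1.7\,U(t).
\]
Put $\ell=\log(t/t_0)$. Then, for some $t'\in[t_0/3,5t/4]$, there is a $(t',\kappa U(t),e^{-C_\kappa\ell})$-block with widths $(C_1L(t'),C_\kappa\ell L(t'))$.
\end{proposition}

\begin{proof}
Write $U=U(t)$, $L=L(t)$ and $t_1=\lfloor t_0/4\rfloor$. By Proposition~\ref{p.log}, $\log t=o(U)$.

\emph{Step 1, a favorable segment.} We find a number $v\ge-0.9U$ and a set $\mathcal I$ of at most $Ce^{2\ell}$ pairs $(a',b')$, each satisfying
\[
t_0/3\le b'-a'\le5t/4,\qquad v\ge-m(b'-a')+U/20,
\]
such that the following event has probability at least $c$: the event $\cR_t$ occurs, and
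\begin{equation}\label{e.segment}
\log Z_{a,b}(x,y)\ge v
\end{equation}
for some $0\le a<b\le t$, $x\in Q_L$, $y\in Q_{2t^2}$ and $(a',b')\in\mathcal I$ with $a-a'$ and $b'-b$ in $[t_1,2t_1]$.

By minimality, one of the conditions in \eqref{e.defU} fails for $U-1$. If the second fails, take $v=U-2$, and let $\mathcal I$ consist of the pairs of multiples of $t_1$ in $[-2t_1,t+2t_1]$ with $b'-a'>2t_1$. The restriction on $y$ comes from Lemma~\ref{l.reg}(ii).

If the first fails, then $m(t')>U-1$ for some $t'\le t$, and necessarily $t'>t_0$. Let $b=t'-2t_1$ and $Y=\log Z_{0,2b}(0,0)$. We have $\EE Y\ge-1.72U$, and $\EE Y^2\le CU^2$ by Corollary~\ref{c.mom}. Hence $\PP(Y\ge-1.76U)\ge c$. On $\cR_t$,
\[
Z_{0,2b}(0,0)\le(2t^2)^d\sup_{Q_{t^2}}Z_{0,b}(0,\cdot)\,\sup_{Q_{t^2}}Z_{b,2b}(\cdot,0)+e^{-t^2}.
\]
If also $Y\ge-1.76U$, then one of the two suprema exceeds $e^{-0.9U}$. They have the same law by time reversal. So we may take $v=-0.9U$ and $\mathcal I=\{(-t_1,b+t_1)\}$.

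\emph{Step 2, deterministic endpoints.} Let $r=\sqrt{\delta t_1U}$. By Lemma~\ref{l.reg}(i), on $\cR_t$ the bound \eqref{e.segment} implies
\begin{equation}\label{e.cells}
\int_{x_0+Q_r}\int_{y_0+Q_r}Z_{a,b}(x,y)\,dy\,dx\ge e^{v-\delta U}
\end{equation}
for the nearest points $x_0,y_0\in r\Z^d$. Fix $x_0,y_0,a',b'$, and let $G$ be the event that $\log Z_{a',b'}(x_0,y_0)\ge v-U/40$.

Condition on $\F_{a,b}$ and suppose that \eqref{e.cells} holds. We extend the segment to $(a',x_0)$ and $(b',y_0)$, and apply Jensen's inequality with respect to the normalized integrand in \eqref{e.cells}. By Corollary~\ref{c.mom} at time $t_0$, the two extensions reduce the logarithm by at most
\[
C\big(U(t_0)+\log t+r^2/t_1\big)\le C\delta U
\]
with conditional probability at least $\frac12$. For a small universal $\delta$, this gives $\PP(G\,|\,\F_{a,b})\ge\frac12$.

By independence, conditioning on $\F_{a,b}$ amounts to conditioning first on $\F_{a,\infty}$ and then on $\F_{-\infty,b}$. Two applications of Doob's inequality, as in \cite{Cai70}, yield
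\[
\EE\max_{a<b}\PP(G\,|\,\F_{a,b})^2\le16\,\PP(G).
\]
So the probability that \eqref{e.cells} holds for some allowed $a,b$ is at most $64\,\PP(G)$.

Let $p_0$ be the maximum over $\mathcal I$ of $\PP(F_{0,b'-a'}(0,0)\ge v-U/40)$. Then $\PP(G)\le p_0$. Also $\PP(G)\le Ce^{-c|y_0-x_0|/L}$, by Proposition~\ref{p.exp} at time $2t$. Taking the geometric mean of these bounds and summing over $x_0,y_0,a',b'$, we get
\[
c\le C\sqrt{p_0}\,e^{2\ell}(L/r)^{2d}.
\]
Hence, for some $t'\in[t_0/3,5t/4]$,
\begin{equation}\label{e.moderate}
\PP\big(F_{0,t'}(0,0)\ge-m(t')+U/40\big)\ge e^{-C\ell}.
\end{equation}

\emph{Step 3, amplification.} Write $F_{0,t'}(0,0)$ as $g(\cN)$ in law. We have $-CU\le g(0)\le-m(t')$. By \eqref{e.moderate}, $g(C\sqrt\ell)\ge g(0)+U/40$. Convexity gives, for every $\kappa'\ge1$,
\[
\PP\big(F_{0,t'}(0,0)\ge\kappa'U\big)\ge p_1:=e^{-C\kappa'^2\ell}.
\]
For $x,y\in Q_{C_1L(t')}$ we have $\log q_{t'}(y-x)\ge-CU$. Take $\kappa'=\kappa+C$ and $D=C\kappa'^2\ell L(t')$. By stationarity and Lemma~\ref{l.conf} at time $t'$,
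\[
\PP\big(Z^D_{0,t'}(x,y)\ge e^{(\kappa+1)U}\big)\ge p_1/2.
\]
Given $\nu,\nu'$, the set of pairs $(x,y)$ for which this event occurs has $\nu\otimes\nu'$-mass at least $p_1/4$, with probability at least $p_1/4$. Since $\ell\le\log t=o(U)$, we have $p_1/4\ge e^{-U}$, which completes the proof.
\end{proof}

\section{Power-law lower bounds}\label{s.growth}

We now combine the previous sections. First we prove that $U$ grows like a power, and then we transfer this to the quantities in Theorem~\ref{t.main}.

\subsection{Covering the scales by windows}

\begin{proposition}\label{p.growth}
There is a universal $c_0\in(0,\frac1{25}]$ such that $U(T)\ge T^{c_0}$ for all large $T$.
\end{proposition}

\begin{proof}
Fix
\[
\kappa=2C_1+2,\qquad C_*=\lceil4C_\kappa/\eps\rceil,\qquad R=200C_*,\qquad K=\delta^{-R}.
\]
Let $\ell_*$ be a universal constant, large in terms of these and of $S_0(K)$, and put $c_0=\min\{1/25,1/(2\ell_*)\}$. Suppose that $T$ is large and $U(T)<T^{c_0}$.

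\emph{Step 1, choice of scales.} Let $\bar k=\lfloor\log_2T\rfloor$. For $i\ge0$ define
\[
k_i=\min\{k:U(2^k)\ge4\delta^{-i}\log T\}\wedge\bar k,\qquad\ell_i=k_{i+1}-k_i,\qquad\bar\ell_i=k_{i+R}-k_{i+1}.
\]
As $T\to\infty$ we have $k_0\to\infty$, and Proposition~\ref{p.log} gives $k_R\le\bar k/100$. Therefore
\[
\sum_i\bar\ell_i\ge0.99(R-1)\bar k.
\]
Call $i$ \emph{good} if $\bar\ell_i\ge\max\{C_*\ell_i,\ell_*\}$. At most $\log_2U(T)\le2c_0\bar k$ indices have $\bar\ell_i>0$. So the indices that are not good contribute at most $(C_*+1)\bar k$ to the sum, and the good ones contribute at least $0.975R\bar k$. We keep the good indices in one residue class modulo $R$, chosen so that their $\bar\ell_i$ add up to at least $0.975\bar k$.

\emph{Step 2, each good index gives a window.} Let $i$ be good, $t_0=2^{k_i-1}$ and $T'=2^{k_{i+R}-1}$. For $k_{i+1}\le k<k_{i+R}$,
\[
U(t_0)\le\delta U(2^k),\qquad U(T')\le KU(2^k),\qquad4\log T\le U(2^k).
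\]
By the middle inequality, there is $k$ with $k_{i+1}<k\le k_{i+1}+2+2\log K$ such that $t=2^k$ satisfies $U(2t)\le1.7U(t)$. Proposition~\ref{p.blocks} gives a block of length $t'\in[t_0/3,5t/4]$ with $u=\kappa U(t)$.

Let $S=\log(T'/t')$. Since $\bar\ell_i\ge\max\{C_*\ell_i,\ell_*\}$, we have
\[
S\ge0.99\,\bar\ell_i\log2\ge S_0(K),\qquad C_\kappa\log(t/t_0)\le\eps S.
\]
Take $\lambda=4\log T$, which is allowed by \eqref{e.trivloc}. Then
\[
C_1U(t')+\lambda+U(T')/K\le(2C_1+2)U(t)=u.
\]
Thus $(t',T')$ is a $K$-window.

\emph{Step 3, conclusion.} If $i<i'$ are retained indices, then $i'\ge i+R$. So the value of $T'$ for $i$ is at most the value of $t_0\le3t'$ for $i'$. The total length of the windows is at least $0.96\,\bar k\log2\ge0.95\log T$. Corollary~\ref{c.key} gives $U(T)\ge T^{1/25}$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{t.main}}\label{s.final}
\emph{Step 1, a scale with likely blocks.} Let $\bar k=\lfloor\frac1{10}\log_2T\rfloor$, and let $k\le\bar k$ maximize $2^{-c_0k/2}U(2^k)$. By Proposition~\ref{p.growth},
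\[
U(2^k)\ge2^{c_0\bar k/2},\qquad U(2^{k-j})\le2^{-c_0j/2}U(2^k)\quad(0\le j\le k).
\]
Replace $k$ by $k+1$ as long as $U(2^{k+1})>1.7U(2^k)$. This preserves both properties. By Lemma~\ref{l.apriori} and $1.7>2^{0.76}$, it stops before $k$ reaches $5\bar k$.

Write $t=2^k\le\sqrt T$, $U=U(t)\ge cT^{c_0/20}$ and $L=L(t)$. Proposition~\ref{p.blocks} applies with $t/t_0$ equal to a universal constant. For any fixed $\kappa$, it gives a $(t',\kappa U,p)$-block with $t'\le5t/4$ and widths $(C_1L(t'),D)$, where $p\ge c$ and $D\le CL$. Here the constants depend on $\kappa$. Put $\tau_1=t/2$ and $\tau=\tau_1+t'\le2t$.

By Corollary~\ref{c.mom} and Proposition~\ref{p.exp}, there is a universal $C_2$ such that
\begin{equation}\label{e.C2}
\PP\Big(\int_{Q_1}Z_{0,\tau_1}(0,y)dy\ge e^{-C_2U}\Big)\ge0.9,\qquad\PP\Big(\int Z_{0,\tau}(0,y)dy\le e^{C_2U}\Big)\ge0.9.
\end{equation}
We take $\kappa=2C_2+2$. By Lemma~\ref{l.conf} we can choose $D'\le CL$ such that
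\begin{equation}\label{e.exit}
\PP\Big(\int(Z_{0,\tau}-Z^{D'}_{0,\tau})(0,y)dy\ge1\Big)\le p/10.
\end{equation}

\emph{Step 2, two tubes.} Let $x=(D+D'+2)e_1$ and $v=x/\tau_1$. Let $\hat Z$ be either the translated propagator $Z(x+\cdot,x+\cdot)$ or the sheared propagator $Z^{(v)}$. Set
\[
f=\log\int Z_{0,\tau}(0,y)dy,\qquad\hat f=\log\int\hat Z_{0,\tau}(0,y)dy.
\]
Let $G_1$ be the first event in \eqref{e.C2}. Let $G_2$ be the event that the block succeeds on $[\tau_1,\tau]$, with $\nu$ proportional to $Z_{0,\tau_1}(0,\cdot)$ on $Q_1$ and $\nu'$ uniform on $Q_1$. Let $G_3$ be the event that $\int\hat Z^{D'}_{0,\tau}(0,y)dy\le e^{C_2U}$.

After time $\tau_1$, the events $G_2$ and $G_3$ use disjoint parts of the noise, so they are independent given $\F_{0,\tau_1}$. Hence $\PP(G_1\cap G_2\cap G_3)\ge0.8p$. Applying \eqref{e.exit} to $\hat Z$, we find that, with probability at least $0.7p$,
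\[
f\ge(\kappa-C_2)U,\qquad\hat f\le C_2U+\log2.
\]
Therefore
\begin{equation}\label{e.diff}
\EE|f-\hat f|^2\ge cU^2.
\end{equation}

\emph{Step 3, conclusion.} By time reversal, the field $w\mapsto\log\int Z_{0,\tau}(w,y)dy$ has the law of $h(\tau,\cdot)-\gamma\tau$. For the translation, \eqref{e.diff} thus gives
\[
4\Var h(\tau,0)\ge\EE|h(\tau,x)-h(\tau,0)|^2\ge cU^2.
\]
For the shear, consider
\[
f_w=\log\int Z^{(w)}_{0,\tau}(0,y)dy=\log\int e^{w\cdot y-\|w\|^2\tau/2}Z_{0,\tau}(0,y)dy.
\]
This is a stationary field of $w$. Its gradient at $w=0$ is the quenched mean $\int y\rho(\tau,y)dy$, as in \cite[Section 2]{GK23}. Integrating the gradient along the segment from $0$ to $v$, we obtain
\[
cU^2\le\EE|f_v-f_0|^2\le\|v\|^2\,\EE\int\|y\|^2\rho(\tau,y)dy.
\]
Since $\|v\|^2\le CU/\tau$, the last expectation is at least $c\tau U$. For large $T$ we have $\tau\le T$ and $\|x\|\le CL\le T$. The theorem follows at time $\tau$, with $c_*=c_0/21$. \qed

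\appendix
\section{Regularity and an a priori bound}

\subsection{Proof of Lemma~\ref{l.reg}}
Let $\omega$ be a Brownian bridge from $(0,0)$ to $(t,0)$, and put
\[
\mathcal H(\omega;x,y)=\beta\int_0^t\xi\big(\sigma,\omega_\sigma+x+(y-x)\sigma/t\big)d\sigma.
\]
Then $e^{F_{0,t}}$ is $\E_\omega e^{\mathcal H}$ times a constant that is at most $e^{C_\beta t}$. For fixed $\omega$, the variable $\mathcal H$ and each of its derivatives in $(x,y)$ is a centered Gaussian of variance at most $C_\beta t$. So each derivative of $e^{F_{0,t}}$ has first absolute moment at most $e^{C_\beta t}$. The embedding $W^{2d,1}([0,1]^{2d})\subset C([0,1]^{2d})$ gives the first claim. Statement (ii) follows from it by Markov's inequality, summing the Gaussian factor $q_{b-a}$ over pairs of unit cubes.

Let $\langle\cdot\rangle$ denote the Gibbs average with weight $e^{\mathcal H}$. A derivative of $F_{0,t}$ of order $k\ge1$ is bounded by a constant times a finite sum of terms $\langle1+|V|^k\rangle$, where $V$ is a derivative of $\mathcal H$. By Jensen's inequality,
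\[
\langle e^{|V|}\rangle\le\E_\omega e^{\mathcal H+|V|}\,\E_\omega e^{-\mathcal H},
\]
so $\EE\langle e^{|V|}\rangle\le e^{C_\beta t}$. The function $r\mapsto\log^k(e^k+r)$ is concave on $[0,\infty)$, and hence $\EE\langle|V|^k\rangle\le C_\beta t^k$. The same embedding now gives
\[
\EE\sup_{[0,1]^{2d}}|\nabla F_{0,t}|\le C_\beta t^{2d+1}.
\]
Statement (i) follows by a union bound over the $O(T^{2+4d})$ choices of times and unit cubes. \qed

\subsection{Proof of Lemma~\ref{l.apriori}}
The variable $F_{a,b}(x,y)$ is a Lipschitz function of $\dot W$ with constant $C_\beta\sqrt{b-a}$. Apply Gaussian concentration on a grid of mesh $T^{-31}$ and use Lemma~\ref{l.reg}(i). With probability tending to one, $\cR_T$ occurs and
\[
|F_{a,b}(x,y)+m(b-a)|\le T^{0.55}\qquad\text{for all }0\le a<b\le2T,\ x,y\in Q_{2T^2}.
\]
On this event $M(T,T)\le T^{0.55}$. On the same event, the Chapman--Kolmogorov equation for $Z_{0,2T}(0,0)$ at time $T$, together with Lemma~\ref{l.reg}(ii), gives
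\[
2m(T)\le m(2T)+4T^{0.55}.
\]
Iterating this inequality and using $m(t)/t\to0$, we get $m(T)\le CT^{0.55}$ for large $T$. Thus $U=\lfloor T^{0.6}\rfloor$ satisfies \eqref{e.defU} for large $T$, whatever the fixed value of $\eta$. \qed

\end{document}
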